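\documentclass[12pt,twoside]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red,urlcolor=red]{hyperref}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customtheorem}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\ZZ}{{\widehat{\mathbb Z}}}
\def\Aut{\operatorname{Aut}}
\def\Out{\operatorname{Out}}
\def\inn{\operatorname{inn}}
\def\Inv{\operatorname{Inv}}
\def\End{\operatorname{End}}
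\def\GL{\operatorname{GL}}
\def\Conf{\operatorname{Conf}}
\def\GT{\widehat{\operatorname{GT}}}
\def\cM{{\mathcal M}}
\def\cA{{\mathcal A}}
\def\cP{{\mathcal P}}
\def\G{{\Gamma}}
\def\U{{\Upsilon}}
\def\PG{{\mathrm{P}\Gamma}}
\def\kG{{\check\Gamma}}
\def\kPG{{\mathrm{P}\check\Gamma}}
\def\hG{{\widehat\Gamma}}
\def\hU{{\widehat\Upsilon}}
\def\hp{{\widehat\pi}}
\def\hF{{\widehat F}}
\def\kB{{\check B}}
\def\dd{\partial}
\def\ssm{\smallsetminus}
\def\ol{\overline}
\def\td{\tilde}
\def\co{\colon\thinspace}

\begin{document}

\title[The inertia condition in higher genus]{The inertia condition for procongruence mapping class groups of higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be an orientable surface of genus $g\geq 3$ with $n\geq 0$ punctures, and let $\kG(S)$ be the closure of its mapping class group in $\Out(\hp_1(S))$. We prove that every automorphism of $\kG(S)$ permutes the procyclic subgroups generated by profinite Dehn twists. This removes the inertia condition from a theorem of Boggi and gives an isomorphism
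\[\Out(\kG(S))\cong\GT\]
with the profinite Grothendieck-Teichm\"uller group. The corresponding result for the pure group is proved for $n\leq 2g$. The main step is to show that an involution of $\kG(S)$ which acts as $-1$ on homology is conjugate to a hyperelliptic involution. As an application, every automorphism of the \'etale fundamental group of the moduli stack of genus $g$ curves over $\Q$ preserves the congruence kernel and is inner modulo this kernel.
\end{abstract}

\maketitle

\section{Introduction}
Let $S=S_{g,n}$ be the complement of $n$ points in a closed oriented surface $S_g$ of genus $g$. We write $\G(S)$ for its mapping class group, $\PG(S)$ for the pure mapping class group and $\hG(S)$ for the profinite completion of $\G(S)$. The closures $\kG(S)$ and $\kPG(S)$ of $\G(S)$ and $\PG(S)$ in $\Out(\hp_1(S))$ are the \emph{procongruence mapping class groups}. Thus $\hG(S)$ is the geometric \'etale fundamental group of the moduli stack $\cM(S)$, and $\kG(S)$ is the monodromy group of the universal curve over it. The kernel of $\hG(S)\to\kG(S)$ is the \emph{congruence kernel}. It is trivial for $g\leq 2$ and unknown for $g\geq 3$.

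Ivanov's computation of $\Aut(\G(S))$ (cf.\ \cite{Ivanov}) has two parts. One shows that automorphisms preserve Dehn twists, and then one classifies the automorphisms with this property. For procongruence groups, the second part was carried out by Boggi in \cite{Aut}. Say that an automorphism satisfies the \emph{inertia condition} $\I_0$ if it fixes the conjugacy class of the subgroup $\tau_\gamma^\ZZ$, where $\tau_\gamma$ is the twist about a nonseparating curve. For $g\geq 3$, \cite[Theorem~A]{Aut} gives natural isomorphisms
\begin{equation}\label{boggi}
\Out^{\I_0}(\kG(S))\cong\GT\qquad\mbox{and}\qquad\Out^{\I_0}(\kPG(S))\cong\Sigma_n\times\GT,
\end{equation}
where $\GT$ is the profinite Grothendieck-Teichm\"uller group and $\Sigma_n$ is the symmetric group.

The first part asks whether the inertia condition is automatic. It was settled in genus $0$ by Hoshi, Minamide and Mochizuki \cite{HMM}. The surfaces $S_{1,2}$ and $S_2$, whose mapping class groups are closely related to braid groups, are treated in \cite{MN} and \cite{Aut}. In positive genus, the question is singled out in \cite{Aut} as a major open problem, and, to our knowledge, it has not been answered for any surface of genus at least $3$. Our main result answers it for $\kG(S)$ for all these surfaces:

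\begin{customtheorem}{A}Let $g\geq 3$.
\begin{enumerate}
\item For all $n\geq 0$, every automorphism of $\kG(S)$ satisfies the inertia condition. Hence:
\[\Out(\kG(S))\cong\GT.\]
\item For $n\leq 2g$, every automorphism of $\kPG(S)$ satisfies the inertia condition. Hence:
\[\Out(\kPG(S))\cong\Sigma_n\times\GT.\]
\end{enumerate}
\end{customtheorem}

By \cite[Theorem~3.12 and Corollary~3.15]{Aut}, these automorphisms then permute the subgroups generated by profinite Dehn twists of all types.

In the discrete group, twists are recognized by means of the Nielsen-Thurston classification, for which we have no profinite substitute. In genus $0$, they are recognized by means of normal free subgroups, and no such subgroups are available for a closed surface of genus $\geq 3$. We use torsion instead. By a \emph{hyperelliptic involution} of $S$, we mean the class of a hyperelliptic involution of $S_g$ which preserves the set of punctures.

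\begin{customtheorem}{B}Let $g\geq 3$. An involution of $\kG(S)$ which acts as $-1$ on $H_1(S_g,\Z_2)$ is conjugate to a hyperelliptic involution $\iota\in\G(S)$. The centralizer of $\iota$ in $\kG(S)$ is the profinite completion of its centralizer in $\G(S)$.
\end{customtheorem}

Modulo $\iota$, this centralizer is a profinite mapping class group of genus $0$. So Theorem~B reduces Theorem~A to \cite{HMM}.

The proof of Theorem~B has three steps. In the first, we show that the given involution has exactly $2g+2$ ``fixed points''. In the second, we identify its ``quotient surface'' with a punctured sphere. To do so, we place a symmetric pair of auxiliary points next to each of $2g+1$ fixed points, move all these pairs into a neighbourhood of the remaining one, and then forget the $2g+1$ fixed points. The motion is provided by Smith theory for profinite surface braid groups (Section~\ref{smith}). The outcome is an automorphism $\beta$ of the profinite surface group which conjugates the involution to a standard one and normalizes the group of point pushing maps. In the third step, we show that $\beta$ belongs to $\kG(S_g)$, by a doubling argument modelled on Whitehead's lemma in algebraic $K$-theory.

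\begin{remark}\label{credits}
Torsion has been used to prove rigidity of discrete mapping class groups by Harvey and Korkmaz \cite{HK}, and in the profinite setting by Lochak and Schneps \cite{LS} and by Boggi and Funar \cite{BF2}. In genus $\leq 2$, torsion elements of $\hG(S)$ and their centralizers are determined in \cite{Sym}. There one can use cohomological goodness and the congruence subgroup property, neither of which is known for $g\geq 3$. Letting a point approach a cusp is a basic device in the work of Asada \cite{Asada} and of Hoshi and Mochizuki \cite{HM}.

Our third step depends in an essential way on Boggi's description of curve stabilizers in $\kG(S)$ (Theorem~\ref{stab}), which we quote and do not reprove. The isomorphisms~\eqref{boggi} rest on the same result.
\end{remark}

\subsection{Applications to anabelian geometry}
For a number field $\K$, let $\hG(S)_\K$ be the \'etale fundamental group of $\cM(S)_\K$, and let $\mu\co\hG(S)_\K\to\kG(S)_\K$ be the epimorphism onto its image in $\Out(\hp_1(S))$. The group $\kG(S)_\K$ is an extension of the absolute Galois group $G_\K$ by $\kG(S)$ (cf.\ \cite{HM}). Let $\kG^\pm(S)$ be the closure of the extended mapping class group $\G^\pm(S)$. The rigidity theorems of \cite{BF}, \cite{BF2} and \cite{Aut} for these groups assume the inertia condition, and Theorem~A removes this hypothesis:

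\begin{corollary}\label{complete}For $g\geq 3$, all automorphisms of $\kG(S)_\Q$ and of $\kG^\pm(S)$ are inner.
\end{corollary}

For closed surfaces, we also obtain a statement about the \'etale fundamental group itself. It proves Grothendieck's anabelian conjecture for automorphisms of $\cM_g$ up to the congruence kernel:

\begin{customtheorem}{C}Let $S$ be closed of genus $g\geq 3$. Every homomorphism $\hG(S)_\K\to\kG(S)_\K$ over $G_\K$ with open image is conjugate to $\mu$ by an element of $\kG(S)$. In particular, every automorphism of $\hG(S)_\Q$ preserves the congruence kernel and is inner modulo it.
\end{customtheorem}

Since the method needs an involution, it does not settle the inertia condition for $\kPG(S)$ with $n>2g$, or for arbitrary open subgroups of $\kG(S)$. Nor do we determine $\Out(\hG(S))$.

\section{Notations and preliminary results}
\subsection{Conventions}\label{conventions}
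Surfaces are connected, oriented and of finite type. From now on, $g\geq 3$. In a profinite group, subgroups are closed, generation is topological and homomorphisms are continuous. The symbol $\amalg$ denotes free profinite products, with or without amalgamation. We put $H:=H_1(S_g,\Z_2)$ and write $f_\ast$ for the action of $f$ on $H$.

For $R$ a hyperbolic surface, we identify $\hp_1(R)$ with its group of inner automorphisms. An essential or peripheral simple loop generates its own centralizer in $\hp_1(R)$. The profinite fundamental group of a component of the complement of a multicurve embeds in $\hp_1(R)$ and is its own normalizer (cf.\ \cite[Lemmas~2.3 and~3.2]{congtop}). We also recall that a subgroup of a profinite group is never conjugate to a proper subgroup of itself.

\subsection{Birman exact sequences}\label{birman}
For $R$ hyperbolic without boundary and $\cP\subset R$ a set of $k$ points, let $\kG(R,\cP)$ be the stabilizer of $\cP$ in $\kG(R\ssm\cP)$. Filling in $\cP$ defines an epimorphism $\kG(R,\cP)\to\kG(R)$, whose kernel is the profinite completion of the $k$-strand braid group of $R$. We denote by $\Pi_k(R)$ the pure subgroup of this kernel. For $k=1$, we have $\Pi_1(R)=\hp_1(R)$, and $\kG(R,\cP)$ is the inverse image of $\kG(R)$ in $\Aut(\hp_1(R))$ (cf.\ \cite{HM} and \cite[Corollary~4.7 and Proposition~4.9]{congtop}).

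\subsection{Surfaces with boundary}\label{boundary}
Let $R$ have parameterized boundary, with a base point on each boundary component. Let $\cA(R)$ be the group of automorphisms of the profinite fundamental groupoid on these base points which permute the boundary loops. If $\dd R$ is connected, with boundary loop $\delta$, this is the stabilizer of $\delta$ in $\Aut(\hp_1(R))$, and we choose conventions so that $\tau_{\dd R}=\inn\delta$.

We let $\kG(R,\dd R)$ be the closure in $\cA(R)$ of the relative mapping class group $\G(R,\dd R)$. Since boundary loops generate their centralizers, the kernel of $\cA(R)\to\Out(\hp_1(R))$ is the free $\ZZ$-module on the boundary twists. So an element of $\cA(R)$ lies in $\kG(R,\dd R)$ as soon as its outer class lies in $\kG(R\ssm\dd R)$. The Birman sequences hold for the relative groups with the same kernels.

If $R$ is a subsurface of $R'$, van Kampen's theorem allows us to \emph{extend by the identity} to $R'$ any element of $\cA(R)$ which fixes the base points. This operation is a continuous homomorphism, and so it preserves procongruence mapping classes.

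\subsection{Stabilizers of curves}
We quote the following result (cf.\ \cite[Theorems~4.2 and~4.5, Corollary~6.2]{B1}, \cite[Corollary~4.12]{BF} and \cite[Section~2]{Aut}):

\begin{theorem}\label{stab}Let $\gamma$ be a nonperipheral simple closed curve on $S$. The stabilizer in $\kG(S)$ of the conjugacy class of $\{\gamma,\gamma^{-1}\}\subset\hp_1(S)$ is the closure of the stabilizer of $\gamma$ in $\G(S)$. It is also the centralizer of $\tau_\gamma^k$, for every integer $k\neq 0$. The center of $\kG(S_g)$ is trivial.
\end{theorem}

\subsection{Involutions in profinite groups}
We need three general results. The first is Scheiderer's profinite version of Brown's theorem (cf.\ \cite{Sch1}).

\begin{theorem}\label{brown}Let $E$ be a profinite group with a subgroup $\Pi$ of index $2$ such that $\mathrm{cd}_2\,\Pi<\infty$. Let $\Inv(E)$ be the profinite set of its involutions. For every finite $\F_2[E]$-module $M$ and $i\gg0$, the natural map $H^i(E,M)\to H^i(E,\mathcal C(\Inv(E),M))$ is bijective, where $\mathcal C$ denotes continuous functions.
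\end{theorem}

We use it in the following three forms.
\begin{itemize}
\item[(S1)] If $E$ has no involutions, then $\mathrm{cd}_2\,E=\mathrm{cd}_2\,\Pi$. This is Serre's theorem.
\item[(S2)] If $H^i(E,\F_2)\cong\F_2$ for $i\gg 0$, all involutions of $E$ are conjugate. Otherwise, $\Inv(E)$ splits into two nonempty open invariant subsets. On each of them, the powers of the character $E\to\Z/2$ give nonzero classes, as one sees by restricting to an involution in that subset.
\item[(S3)] If all involutions are conjugate to $s$, and $C$ is the centralizer of $s$ in $\Pi$, the restriction $H^i(E,M)\to H^i(C\times\langle s\rangle,M)$ is bijective for $i\gg0$. This follows from Shapiro's lemma.
\end{itemize}

\begin{theorem}[Scheiderer \cite{Sch2}]\label{freefactor}The fixed subgroup of an involution of a finitely generated free pro-$2$ group is a free factor.
\end{theorem}

\begin{theorem}[Boggi-Zalesskii {\cite[Theorem~A]{BZ}}]\label{good}Let $G$ be a residually finite good group of finite virtual cohomological type. Every involution of $\widehat G$ is conjugate to one of $G$. The centralizer in $\widehat G$ of an involution of $G$ is the closure of its centralizer in $G$.
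\end{theorem}

We apply Theorem~\ref{good} only to groups which are virtually iterated extensions of finitely generated free groups and surface groups. They satisfy its hypotheses.

\subsection{Hyperelliptic mapping class groups}\label{hyp}
Let $\U_g$ be the centralizer of a hyperelliptic involution in $\G(S_g)$, and let $\U(S)$ be its inverse image in $\G(S)$. The closure of $\U(S)$ in $\kG(S)$ is its profinite completion $\hU(S)$ (cf.\ \cite[Theorem~7.2]{HyperNotes}).

Let $\iota$ be a hyperelliptic involution of $S$ which exchanges $k$ pairs of punctures. By the Birman-Hilden theorem, $Z_{\G(S)}(\iota)/\langle\iota\rangle$ lies between $\PG(S_{0,N})$ and $\G(S_{0,N})$, where $N=2g+2+k$. The $N$ marked points are the branch points and the images of the pairs. The closure of $Z_{\G(S)}(\iota)$ in $\kG(S)$ is its profinite completion (cf.\ \cite[Corollary~B]{Sym}).

This centralizer acts on $H/2H$ through its action on the Weierstrass points, followed by a faithful representation of $\Sigma_{2g+2}$. A \emph{symmetric curve} is the inverse image of an embedded arc joining two branch points. The twist about it acts as the transposition of these points.

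\subsection{The symplectic representation}
\begin{lemma}\label{korkmaz}Let $\PG(S)\leq G\leq\G^\pm(S)$, and let $\rho\co G\to\GL(H)$ have infinite image. There are $\Lambda\in\GL(H)$ and a character $\chi\co G/\PG(S)\to\{\pm1\}$ such that $\rho(f)=\chi(f)\Lambda f_\ast\Lambda^{-1}$.
\end{lemma}

\begin{proof}Korkmaz \cite{Korkmaz} proved that, for $g\geq 3$, every nontrivial complex representation of $\PG(S)$ of dimension $2g$ is conjugate to the symplectic one. The same then holds over $\Q_2$. Since $H/2H$ is irreducible, all invariant lattices in $H\otimes\Q_2$ are homothetic, so we can take the conjugating matrix in $\GL(H)$. The character is given by Schur's lemma.
\end{proof}

\section{Involutions of profinite braid groups on two strands}\label{smith}
In this section, $R$ is a hyperbolic surface with at least one puncture and no boundary.

\begin{definition}An involution $j\in\kG(R)$ is \emph{free} if none of its lifts to $\Aut(\hp_1(R))$ is an involution. A \emph{swap} over $j$ is an involution $s\in\kG(R,\{q,q'\})$ which lifts $j$ and exchanges $q$ and $q'$. We denote by $C_R$ the centralizer of $s$ in $\Pi_2(R)$.
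\end{definition}

If $j$ is an actual involution of $R$ without fixed points, the pairs $(x,j(x))$ form a connected surface in the configuration space $\Conf_2(R)$, and $C_R$ is its profinite fundamental group. We prove that $C_R$ behaves in the same way in general.

\subsection{Conjugacy of swaps}
\begin{lemma}\label{swaps}Let $j$ be free. Any two swaps over $j$ are conjugate under $\Pi_2(R)$, and filling in $q'$ maps $C_R$ onto $\Pi_1(R)$.
\end{lemma}

\begin{proof}Put $G_1:=\kG(R,\{q\})$ and $\Pi_1:=\Pi_1(R)$, and let $\sigma$ be a half twist exchanging $q$ and $q'$. Filling in either point, and identifying the two results by means of $\sigma$, gives an epimorphism
\[\kG(R,\{q,q'\})\to(G_1\times_{\kG(R)}G_1)\rtimes\Z/2,\]
which sends $\sigma$ to the exchange of factors. Its kernel $\Omega$ is the kernel of the projection $\hp_1(R\ssm q')=\Pi_1\amalg\langle\sigma^2\rangle\to\Pi_1$. Hence $\Omega$ is projective and $H^1(\Omega,\F_2)=\mathcal C(\Pi_1,\F_2)$, where $x\in\Pi_1$ labels the conjugate of $\sigma^2$ by a lift of $(x,1)$. The centralizer of $\sigma^2$ contains $\sigma$ and lifts of all diagonal elements. Therefore $(a,b)$ acts on labels by $x\mapsto axb^{-1}$, and $\sigma$ acts by inversion.

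A swap $s$ over $j$ has image $\bar s=(a,a^{-1})\sigma$, with $a\in G_1$ over $j$. All such elements are conjugate under $\Pi_1\times\Pi_1$, and the centralizer of $\bar s$ in this group is $\{(x,a^{-1}xa)\}$. The element $\bar s$ fixes the label $x$ only if $(x^{-1}a)^2=1$, which is impossible because $j$ is free. So $H^1(\Omega,\F_2)$ is an induced $\langle s\rangle$-module, and $H^i(\Omega\rtimes\langle s\rangle,\F_2)\cong\F_2$ for $i\geq 3$.

By (S2), all involutions over $\bar s$ are conjugate under $\Omega$. This proves the first claim. It also shows that every element of $\Pi_1\times\Pi_1$ which centralizes $\bar s$ lifts to $C_R$, which proves the second.
\end{proof}

\subsection{A van Kampen theorem for centralizers}
Let $R=U\cup V$, where $U$ and $V$ are open subsurfaces, $U$ is hyperbolic and $A:=U\cap V$ is an annulus. Let $\upsilon$ be an involution of $V$ without fixed points which preserves $A$. Take $q\in A$ and $q'=\upsilon(q)$.

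\begin{lemma}\label{vankampen}Let $f_\nu$ be a sequence of homeomorphisms of $R$ which agree with $\upsilon$ on $V$. Assume that it converges, in both $\kG(R,\{q,q'\})$ and $\kG(U,\{q,q'\})$, to a swap over a free involution. Then $C_R$ is generated by the image of $C_U$ and by the braids $(\gamma,\upsilon\gamma)$, for $\gamma$ a loop in $V$ based at $q$.
\end{lemma}

\begin{proof}Let $X$ be one of $R,U,V,A$. The homeomorphisms $(x,y)\mapsto(f_\nu(y),f_\nu(x))$ of $\Conf_2(X)$ fix $(q,q')$. The automorphisms of $\Pi_2(X):=\hp_1(\Conf_2(X))$ which they induce converge to an involution $s$. Put $E_X:=\Pi_2(X)\rtimes\langle s\rangle$, and let $C_X$ be the centralizer of $s$ in $\Pi_2(X)$.

Each $E_X$ has a single class of involutions. For $R$ and $U$, this is Lemma~\ref{swaps}. For $X=V$ or $A$, the element $s$ comes from an involution of the aspherical manifold $\Conf_2(X)$, whose fixed set $\{(x,\upsilon x)\}\cong X$ is connected. By classical Smith theory, an involution of the universal cover has a nonempty connected fixed set. So the discrete group $\pi_1(\Conf_2(X))\rtimes\langle s\rangle$ has one class of involutions, and the braids centralizing $s$ are the $(\gamma,\upsilon\gamma)$. By Theorem~\ref{good}, $E_X$ has one class as well, and these braids generate $C_X$.

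We claim that, for every finite $\F_2[E_R]$-module $M$ and $i\gg0$, the sequence
\begin{equation}\label{MV}
H^i(E_R,M)\to H^i(E_U,M)\oplus H^i(E_V,M)\to H^i(E_A,M)
\end{equation}
is exact. Let $\mathcal K$ be the total complex of the diagram of continuous cochains
\[C^\bullet(\Pi_2(R),M)\to C^\bullet(\Pi_2(U),M)\oplus C^\bullet(\Pi_2(V),M)\to C^\bullet(\Pi_2(A),M).\]
The four configuration spaces are aspherical and have good fundamental groups. Hence
\[H^\bullet(\mathcal K)=H^\bullet(\Conf_2(R),\Conf_2(U)\cup\Conf_2(V);M),\]
which is finite. The complement of $\Conf_2(U)\cup\Conf_2(V)$ is the disjoint union of the closed sets $(R\ssm U)\times(R\ssm V)$ and $(R\ssm V)\times(R\ssm U)$. So $H^\bullet(\mathcal K)$ is the direct sum of the cohomology groups with supports in these two sets.

The classes of $H^\bullet(\mathcal K)$ are represented by finitely many locally constant cochains. On them, for large $\nu$, the element $s$ acts as the homeomorphism $(x,y)\mapsto(f_\nu(y),f_\nu(x))$ combined with the action of $s$ on $M$. Thus $s$ exchanges the two summands, and $H^\bullet(\mathcal K)$ is a free $\F_2[\langle s\rangle]$-module. By the Hochschild-Serre spectral sequence, the analogue of $\mathcal K$ for the groups $E_X$ has no cohomology in high degrees. This proves the claim.

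Let $C_0\leq C_R$ be generated by the images of $C_U$ and $C_V$. Let $Q$ be a finite quotient of $\Pi_2(R)$ on which $s$ acts. Take for $M$ the module of functions $Q\to\F_2$, on which $\Pi_2(R)$ acts by translation. The functions supported on the fixed subgroup $Q^s$ form a direct summand $M'$ of $M$ as a $C_R\times\langle s\rangle$-module, and $s$ acts trivially on $M'$. By (S3) and the K\"unneth formula, $H^0(C_X,M')$ is a direct summand of $H^i(E_X,M)$, naturally in $X$.

The exactness of~\eqref{MV} now shows that every $C_0$-invariant element of $M'$ is $C_R$-invariant. Applying this to the characteristic function of the image of $C_0$, we see that $C_0$ and $C_R$ have the same image in $Q$. Since $Q$ is arbitrary, $C_0=C_R$.
\end{proof}

\section{Hyperelliptic involutions of procongruence mapping class groups}\label{involutions}
In this section, we prove Theorem~B. We fix an involution $j\in\kG(S_g)$ with $j_\ast=-1$, and we put $m:=2g+1$.

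\subsection{Fixed points}
A \emph{$k$-lift} of $j$ is an involution $j_k\in\kPG(S_{g,k})$ which maps to $j$. Given one, put $F:=\hp_1(S_{g,k})$, and let $\Delta$ be the inverse image of $\langle j_k\rangle$ in $\Aut(F)$. By Section~\ref{birman}, the $(k+1)$-lifts over $j_k$ are exactly the involutions of $\Delta$.

\begin{lemma}\label{fixedpoints}Let $j_k$ be a $k$-lift of $j$.
\begin{enumerate}
\item A simple loop $c_i\in F$ around a puncture is the square of an element $x_i\in\Delta\ssm F$.
\item We have $k\leq 2g+2$, with equality if and only if $\Delta$ has no involutions. In that case, any $m$ of the $x_i$ form a basis of $H_1(\Delta,\F_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}(i): Since $j_k$ preserves the conjugacy class of $c_i$, some $x\in\Delta\ssm F$ commutes with $c_i$. Then $x^2\in\langle c_i\rangle$. Multiplying $x$ by a power of $c_i$, we can assume that $x^2=c_i$ or $x^2=1$. In the second case, fill in the other punctures. We get an involution of the pro-$2$ completion of $\pi_1(S_{g,1})$ which fixes $c_i$. By Theorem~\ref{freefactor}, it fixes a nonzero vector of $H$, which contradicts $j_\ast=-1$.

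(ii): Let $k\geq 1$. The transfer $H_1(\Delta,\F_2)\to H_1(F,\F_2)$ sends $x_i$ to $c_i$, so any $k-1$ of the $x_i$ are independent. Since the $c_i$ are squares in $\Delta$, we have $\dim H_1(\Delta,\F_2)\leq 2g+1$. This proves the inequality and the last claim. The inequality also shows that $\Delta$ has no involutions when $k=2g+2$.

Conversely, let $k\geq 0$, assume that $\Delta$ has no involutions, and apply (S1). If $k=0$, the spectral sequence $H^p(\Z/2,H^q(F,\F_2))$ has entries of dimensions $1,2g,1$ in every column. So $H^i(\Delta,\F_2)\neq0$ for all $i$, a contradiction. Thus $k\geq 1$ and $\mathrm{cd}_2\,\Delta=1$. The maximal pro-$2$ quotient of $\Delta$ is then free, of rank $\dim H_1(F,\Q_2)^{j_k}=k-1$. Schreier's formula gives $2g+k-1=2(k-2)+1$, that is, $k=2g+2$.
\end{proof}

By the lemma, $j$ has a $(2g+2)$-lift. We fix one, name the punctures $w_0,\ldots,w_m$, and replace $w_0$ by a boundary circle which carries the base point. We call the resulting surface $R$ and its boundary loop $\delta$. The loops $c_1,\ldots,c_m$ are oriented so that their sum is homologous to $\delta$. Let $J\in\Delta\ssm F$ be a square root of $\delta$. By Section~\ref{boundary}, we have $J\in\kG(R,\dd R)$ and $J^2=\tau_{\dd R}$.

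\subsection{Symmetric surfaces}\label{symmetric}
\begin{definition}A \emph{symmetric surface} is a hyperbolic surface $X$ with one boundary component, together with an element $J_X\in\kG(X,\dd X)$ such that $J_X^2=\tau_{\dd X}$. We let $\Delta(X)$ be the subgroup of $\Aut(\hp_1(X))$ generated by $\hp_1(X)$ and $J_X$, and we let $Z(X)$ be the centralizer of $J_X$ in $\kG(X,\dd X)$.
\end{definition}

The group $Z(X)$ acts on $\Delta(X)$ by conjugation. If $X$ is a double cover of a surface $\ol X$, and $J_X$ is conjugation by the boundary loop of $\ol X$, then $\Delta(X)=\hp_1(\ol X)$. For the symmetric surface $(R,J)$, we have $\Delta(R)=\Delta$. We now enlarge $R$ in two ways.

Let $\ol Y_k$ be a closed annulus with $k$ punctures, with inner and outer boundary loops $x_{\rm in}$ and $x_{\rm out}$. Let $Y_k$ be the connected double cover of the annulus, which has $k$ pairs of punctures. Let $h\in\G(Y_k,\dd Y_k)$ be the lift of the mapping class $\tau_{\rm out}\tau_{\rm in}^{-1}$ of $\ol Y_k$. It is the deck transformation away from the boundary, and $h^2=\tau_{\rm out}\tau_{\rm in}^{-1}$ on $Y_k$. It becomes trivial when the punctures are filled in.

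\smallskip\noindent
\emph{Pairs near the boundary.} Glue the inner boundary of $Y_k$ to a symmetric surface $X$. The result $X_k$, with the element $J_Xh$, is symmetric, and $(X_k)_l=X_{k+l}$. We have
\begin{equation}\label{outer}
\Delta(X_k)=\Delta(X)\amalg_{J_X=x_{\rm in}}\hp_1(\ol Y_k).
\end{equation}
Indeed, the right hand side contains $\hp_1(X_k)$ with index $2$, and conjugation by $x_{\rm out}$ induces $J_Xh$ on it. To see this, note that $h$ acts on $\hp_1(Y_k)$ as conjugation by $x_{\rm out}$, and on $\hp_1(X)$ as conjugation by $x_{\rm out}x_{\rm in}^{-1}$.

Let $D_k$ be the $k$-punctured disc obtained by capping the inner boundary of $\ol Y_k$. Put $\hF_k:=\hp_1(D_k)$, and let $\kB_k$ be the closure of the braid group in $\Aut(\hF_k)$. For $X=R$, killing $\Delta$ in~\eqref{outer} defines an epimorphism
\[r_k\co\Delta(R_k)\to\hF_k.\]

\noindent
\emph{Pairs near the fixed points.} Let $R^c$ be obtained from $R$ by replacing $w_1,\ldots,w_m$ with boundary circles, with twists $\tau_1,\ldots,\tau_m$. There is a lift $\td J\in\kG(R^c,\dd R^c)$ of $J$ such that
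\begin{equation}\label{square}
\td J^2=\tau_{\dd R}\,\tau_1^{-1}\cdots\tau_m^{-1}.
\end{equation}
Explicitly, if $e_i$ is the path to the $i$-th circle which defines $c_i$, put $\td J(e_i):=(Jx_i^{-1})e_i$. Then $\td J^2(e_i)=\delta c_i^{-1}e_i$, as required. The lift is unique, because the $\tau_i$ commute with $\td J$ and generate a torsion free group.

Glue a copy of $Y_1$, along its outer boundary, to each of the $m$ circles, and turn its inner boundary into the puncture $w_i$. The resulting surface $R^\ast$ is symmetric for the product of $\td J$ with the $m$ copies of $h$. As for~\eqref{outer}, the group $\Delta(R^\ast)$ is the amalgam of $\Delta$ with $m$ copies of $\hp_1(\ol Y_1)$, where $x_i$ is identified with the outer loop of the $i$-th copy. Let $x_i^\ast$ be the inner loop of that copy. Killing the $x_i^\ast$ defines a retraction
\[r^\ast\co\Delta(R^\ast)\to\Delta,\]
which sends the loop around the puncture of the $i$-th copy of $\ol Y_1$ to $x_i$.

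\subsection{The quotient surface}\label{quotient}
Both $R^\ast$ and $R_m$ become $(R,J)$ when their $m$ pairs of punctures are filled in. We can therefore identify both surfaces with the complement in $R$ of the same $m$ pairs of points. The outer classes of $J_{R^\ast}$ and $J_{R_m}$ are then involutions over the outer class of $J$, and they exchange the two points of each pair.

These involutions, and those obtained from them by filling in some of the pairs, are free, because otherwise $j$ would have a $(2g+3)$-lift. Applying Lemma~\ref{swaps} to one pair at a time, we find $u\in\Pi_{2m}(R)$ which conjugates the first outer class to the second. The elements $uJ_{R^\ast}u^{-1}$ and $J_{R_m}$ have the same square and differ by a power of the central boundary twist, so they are equal. Thus $u$ induces an isomorphism $\Delta(R^\ast)\cong\Delta(R_m)$.

A peripheral loop has at most one square root in $\Delta(R_m)$, since it generates its own centralizer in $\hp_1(R_m)$. So $u(x_i^\ast)$ is conjugate to $x_i$, and it is killed by $r_m$. Therefore:
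\[r_m\circ u=\theta\circ r^\ast,\qquad\mbox{where}\qquad\theta:=r_m\circ u|_\Delta\co\Delta\to\hF_m.\]
By construction, $\theta$ is surjective and sends $J$ to the boundary loop of $D_m$. It sends $x_i$ to a conjugate of the loop $y_i$ around the $i$-th puncture.

\begin{lemma}\label{theta}The map $\theta$ is an isomorphism. It carries $F=\hp_1(R)$ onto the kernel of the character $\hF_m\to\Z/2$ which is nontrivial on all the $y_i$.
\end{lemma}

\begin{proof}The $x_i$ span $H_1(\Delta,\F_2)$, so $F$ is the inverse image of this kernel. Both groups are free of rank $2m-1$. The surjection between them is then injective, and so is $\theta$.
\end{proof}

In particular, the $x_i$ normally generate $\Delta$, and hence also $\ker r_k$. An element $f\in Z(R_k)$ permutes the punctures $w_i$, and so the conjugacy classes of the $x_i$. It therefore induces an automorphism $\bar f$ of $\hF_k$, which fixes the boundary loop.

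\begin{lemma}\label{braids}For all $k\geq 1$ and $f\in Z(R_k)$, we have $\bar f\in\kB_k$.
\end{lemma}

\begin{proof}For $k=1$, the boundary loop generates $\hF_1$, so $\bar f=1$. We proceed by induction on $k$. The claim holds for the following two kinds of elements.
\begin{itemize}
\item[(a)] Extensions by the identity of elements of $Z(R_l)$, for $1\leq l<k$. Here $\bar f$ is the extension by the identity of an element of $\kB_l$.
\item[(b)] Elements of $\G(Y_k,\dd Y_k)$ which lift a mapping class of $\ol Y_k$. Here $\bar f$ is the braid defined by that class.
\end{itemize}

Elements of kind (b) realize every permutation of the punctures of $Y_k$ which respects the pairs. So we can assume that $f$ fixes all these punctures. Filling in the outermost pair gives an element of $Z(R_{k-1})$. After dividing by its extension, which is of kind (a), we can assume that $f$ becomes trivial when the outermost pair is filled in. After conjugating by an element of kind (b), we can assume instead that this holds for the innermost pair $\{q,q'\}$.

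We now apply Lemma~\ref{vankampen} to the interior of $R_k\cup\{q,q'\}$. Take for $A$ an invariant annulus through $q$ and $q'$ which is parallel to $\dd R$. Let $U$ and $V$ be the unions of $A$ with its inner and its outer side, and let $\upsilon$ be the deck transformation. Take $f_\nu=J_\nu h$, where the $J_\nu\in\G(R,\dd R)$ converge to $J$. The lemma shows that $f$ lies in the subgroup generated by elements of kind (a), with $l=1$, and by elements of kind (b).
\end{proof}

By~\eqref{outer}, $\theta$ extends by the identity to an isomorphism $\theta_1\co\Delta(R_1)\to\hF_{m+1}$.

\begin{proposition}\label{straighten}We have $\theta Z(R)\theta^{-1}\leq\kB_m$ and $\theta_1 Z(R_1)\theta_1^{-1}\leq\kB_{m+1}$.
\end{proposition}

\begin{proof}Let $f\in Z(R)$, and lift it to $\kG(R^c,\dd R^c)$. The lift commutes with $\td J$, by the uniqueness in~\eqref{square}. It therefore extends to an element $f^\ast\in Z(R^\ast)$, which permutes the copies of $Y_1$. This element preserves the subgroup $\Delta$ of $\Delta(R^\ast)$ and acts on it as $f$. So $uf^\ast u^{-1}\in Z(R_m)$ induces $\theta f\theta^{-1}$ on $\hF_m$, and Lemma~\ref{braids} gives the first inclusion.

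For the second, glue $Y_1$ to the outer boundary of all the surfaces involved, and extend $u$ by the identity. The same argument then produces, from $f\in Z(R_1)$, an element of $Z(R_{m+1})$ which induces $\theta_1f\theta_1^{-1}$ on $\hF_{m+1}$.
\end{proof}

\subsection{Automorphisms which normalize the point pushing group}
Let $T:=R\cup\{w_1,\ldots,w_m\}$. This is a compact surface of genus $g$ with connected boundary. Let $T^+$ be obtained by gluing a once punctured annulus to $\dd T$. The point pushing group $\Pi_1(T)$ is a subgroup of $\kG(T^+,\dd T^+)$.

\begin{definition}An element of $\cA(T)$ is \emph{braided} if its extension by the identity to $T^+$ normalizes $\Pi_1(T)$.
\end{definition}

Let us identify $R$ with the double cover of $D_m$ defined by the character of Lemma~\ref{theta}. Its deck transformation defines a hyperelliptic involution $\iota\in\G(S_g)$. Then $\theta$ restricts to an automorphism of $F$ which fixes $\delta$ and the conjugacy classes of the $c_i$. Let $\beta\in\cA(T)$ be the automorphism which it induces. Since $\theta(J)$ is the boundary loop of $D_m$, we have:
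\begin{equation}\label{conj}
\beta j\beta^{-1}=\iota\qquad\mbox{in }\Out(\hp_1(S_g)).
\end{equation}

\begin{lemma}\label{isbraided}The automorphism $\beta$ is braided.
\end{lemma}

\begin{proof}Let $\{q,q'\}$ be the pair of punctures of $R_1$. Filling in $q'$ and the $w_i$ turns $R_1$ into $T^+$. It turns the restriction of $\theta_1$ to $\hp_1(R_1)$ into the extension $\beta^+$ of $\beta$.

Let $x\in\Pi_1(T)$. By Lemma~\ref{swaps}, $x$ is the image of some $f\in\Pi_2(R)\cap Z(R_1)$. By Proposition~\ref{straighten}, $b:=\theta_1f\theta_1^{-1}$ belongs to $\kB_{m+1}$. It becomes trivial when the last puncture is filled in, so $b\in\Pi_1(D_m)$. Like $f$, it fixes each of the punctures $q$ and $q'$ of the double cover. So it belongs to the index $2$ subgroup $\hp_1(R)$ of $\Pi_1(D_m)$.

Pushing along a loop of $D_m$ which lifts to $R$ induces on $R_1$ a pure braid of $q$ and $q'$. Hence $b$ acts on $\hp_1(R_1)$ as an element of $\Pi_2(R)$. Filling in $q'$ and the $w_i$, we get $\beta^+x(\beta^+)^{-1}\in\Pi_1(T)$.
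\end{proof}

\begin{proposition}\label{whitehead}The image in $\Out(\hp_1(S_g))$ of a braided automorphism $\beta$ belongs to $\kG(S_g)$.
\end{proposition}

\begin{proof}Let $X$ be a closed surface of genus $2g$. By Humphries' theorem, $\G(X)$ is generated by the twists about a chain of curves $a_1,\ldots,a_{4g}$ and about a boundary curve of a neighbourhood of $a_1\cup a_2\cup a_3$ (cf.\ \cite[Chapter~4]{FM}). Identify $T$ with a neighbourhood of $a_1\cup\dots\cup a_{2g}$, and let $T'\cong T$ be the closure of its complement. Let $T_2\supset T$ be a neighbourhood of $a_1\cup\dots\cup a_{2g+1}$. It is the union of $T$ with a pair of pants. Each Humphries curve lies in $T_2$ or in $T'$. We extend $\beta$ by the identity to $T_2$ and to $X$.

Capping one boundary component of $T_2$ with a disc gives a splitting
\[\PG(T_2,\dd T_2)=K\rtimes\G(T,\dd T).\]
Replacing that component by a puncture gives $T^+$. Since $K$ contains the twist about that component, its closure consists of all the elements of $\cA(T_2)$ which fix the base points and induce an element of $\Pi_1(T)$ on $T^+$. So $\beta$ normalizes the closure of $K$. It also commutes with $\G(T',\dd T')$.

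Let $G\leq\G(X)$ be generated by the images of $K$ and $\G(T',\dd T')$. It is normalized by $\G(T,\dd T)$, hence by all the Humphries generators. Since it contains a nonseparating twist, $G=\G(X)$. Therefore $\beta$ normalizes $\kG(X)$.

Let $\epsilon\in\G(X)$ exchange $T$ and $T'$. The commutator $\beta\epsilon\beta^{-1}\epsilon^{-1}$ belongs to $\kG(X)$. It is represented by an automorphism of $\hp_1(X)=\hp_1(T)\amalg_{\langle\delta\rangle}\hp_1(T')$ which preserves both factors and restricts to $\beta$ on the first. In particular, it fixes $\delta$. By Theorem~\ref{stab}, it is a limit of mapping classes which preserve $\dd T$. As their action on homology shows, these eventually preserve $T$. The conclusion follows by passing to the quotient of $\hp_1(X)$ by the normal closure of $\hp_1(T')$.
\end{proof}

\subsection{Proof of Theorem~B}
Assume first that $S$ is closed. By~\eqref{conj}, Lemma~\ref{isbraided} and Proposition~\ref{whitehead}, $j$ is conjugate to $\iota$ in $\kG(S_g)$.

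To compute the centralizer, take $j=\iota$, and let $W$ be the set of Weierstrass points. Removing $k$ of them, in a given order, defines a $k$-lift of $\iota$ up to conjugation by $\Pi_k(S_g)$. Call such lifts \emph{standard}. For a standard $k$-lift, $\Delta$ is the profinite completion of the fundamental group of the quotient orbifold. By Theorem~\ref{good}, all $(k+1)$-lifts over it are standard. By induction, all lifts are standard. In particular, every $(2g+2)$-lift is conjugate, under the kernel of $\kG(S_g,W)\to\kG(S_g)$, to the class $\iota_W$ of $\iota$ on $S_g\ssm W$.

It follows that an element $f\in\kG(S_g)$ which commutes with $\iota$ has a lift which commutes with $\iota_W$. After multiplying $f$ by an element of $\U_g$, we can assume that this lift fixes $w_0$. We now apply the above constructions to the lift $\iota_W$. Then $f$ lifts to $Z(R)$, because $J$ is the only lift of $\iota_W$ with square $\tau_{\dd R}$. In this case $\Delta=\hF_m$, and, since all braids lift to $R$, Proposition~\ref{straighten} gives
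\[\theta Z(R)\theta^{-1}\leq\kB_m\leq Z(R)\]
inside the profinite group $\Aut(\hF_m)$. This forces $Z(R)=\kB_m$. Hence the centralizer of $\iota$ in $\kG(S_g)$ is $\hU_g$.

Now let $n\geq 1$. After a conjugation, the given involution of $\kG(S)$ maps to $\iota\in\kG(S_g)$. The involution and its centralizer then lie in the inverse image of $\hU_g$, which is $\hU(S)$. By Theorem~\ref{good}, the involution is conjugate to one of $\U(S)$, whose centralizer is the closure of its discrete centralizer. By Nielsen realization, this is a hyperelliptic involution. By Section~\ref{hyp}, the closure is the profinite completion.\qed

\section{Automorphisms of procongruence mapping class groups}
\subsection{The pure subgroup}
\begin{lemma}\label{pure}The subgroup $\kPG(S)$ is characteristic in $\kG(S)$.
\end{lemma}

\begin{proof}It is enough to show that every epimorphism $\psi\co\G(S)\to\Sigma_n$ kills $\PG(S)$. The group $\PG(S)$ is perfect, so this is clear for $n\leq 4$. Let $n\geq 5$, and let $B\leq\G(S)$ be the braid group of a disc containing all the punctures, with its usual generators $\sigma_i$. The group $\G(S)$ is generated by $B$ and by elements which commute with $\sigma_{n-1}$, namely twists outside the disc and suitable pushes of the first puncture.

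Suppose that $\psi(B)$ is cyclic. Then all the $\sigma_i$ have the same image, which is central and hence trivial. It follows that the perfect group $\PG(S)$ maps onto $\Sigma_n$, which is absurd.

For $n\geq 5$, a noncyclic quotient of the braid group has order at least $n!$ (cf.\ \cite{Kolay}). So $\psi(B)=\Sigma_n$. A nonseparating twist outside the disc then has central, hence trivial, image. This twist normally generates $\PG(S)$.
\end{proof}

\subsection{Proof of Theorem~A}
In view of~\eqref{boggi}, we only have to verify the inertia condition. By Lemma~\ref{pure}, it is enough to do so for an automorphism $\phi$ of one of the following groups $G$. In each case, we choose a hyperelliptic involution $\iota\in G$.
\begin{itemize}
\item $G=\kPG(S)$ and $n\leq 2g$. Here $\iota$ fixes all the punctures.
\item $G=\kG(S)$ and $n>2g$. Here $\iota$ exchanges an even number of pairs of punctures and fixes at most three punctures.
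\end{itemize}
In both cases, at least two Weierstrass points are not punctures. Let $a$ be a symmetric curve through two of them. We will show that $\phi(\tau_a)$ is conjugate to $\tau_a^\lambda$, for some $\lambda\in\ZZ^\ast$. For this, we are free to compose $\phi$ with conjugation by an element of $\kG(S)$.

By Lemma~\ref{korkmaz}, we have $\phi(f)_\ast=\chi(f)\Lambda f_\ast\Lambda^{-1}$ for all $f\in G$. Since $\iota$ induces an even permutation, $\phi(\iota)_\ast=-1$. In the second case $n\geq7$, so the automorphism of $\Sigma_n$ induced by $\phi$ is inner. Thus, in both cases, $\phi(\iota)$ and $\iota$ fix the same number of punctures. This number determines the conjugacy class of a hyperelliptic involution. By Theorem~B, we can then assume that $\phi(\iota)=\iota$.

Let $Z^0$ be the group of elements of $G$ which commute with $\iota$, act trivially on $H/2H$ and preserve each $\iota$-orbit of punctures. By the previous paragraph, $\phi(Z^0)=Z^0$. By Theorem~B and Section~\ref{hyp}, $Z^0/\langle\iota\rangle$ is the profinite completion of $\PG(S_{0,N})$, with $N\geq 8$. The image of $\tau_a^2$ in this group is the twist about a curve which bounds a disc with two marked points.

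By \cite[Corollary~2.8]{HMM} (cf.\ \cite[Section~3.2]{Aut}), every automorphism of this profinite group permutes the conjugacy classes of the subgroups generated by such twists. After a conjugation by an element of $Z^0$, we therefore have
\[\phi(\tau_a)^2\equiv\tau_{\dd D}^\lambda\pmod{\langle\iota\rangle},\]
where $\lambda\in\ZZ^\ast$ and $D$ is a disc in the quotient sphere containing two marked points.

The element $\phi(\tau_a)_\ast$ is a nontrivial transvection. If $D$ contained at most one branch point, its inverse image in $S_g$ would be a union of discs, and the lifts of $\tau_{\dd D}$ would act on $H$ as $\pm1$. So $D$ is a neighbourhood of an arc joining two branch points. Let $b$ be the corresponding symmetric curve of $S_g$. Then $\phi(\tau_a)_\ast^2=\pm(\tau_b^{2\lambda})_\ast$, and unipotence gives $\phi(\tau_a)_\ast=(\tau_b^\lambda)_\ast$.

Reducing modulo $2$, we see that $\phi(\tau_a)$, which commutes with $\iota$, exchanges the two Weierstrass points on $b$. Since $\phi(\tau_a)$ is pure, neither of them is a puncture. So $b$ is a nonseparating curve on $S$, and $\phi(\tau_a)^2=\tau_b^{2\lambda}$.

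In particular, $\phi(\tau_a)$ commutes with $\tau_b^2$, and hence with $\tau_b$ by Theorem~\ref{stab}. So $\phi(\tau_a)\tau_b^{-\lambda}$ is an element of $Z^0$ of order at most $2$ which acts trivially on $H$. As $Z^0/\langle\iota\rangle$ is torsion free, we conclude that $\phi(\tau_a)=\tau_b^\lambda$.\qed

\subsection{Proof of Corollary~\ref{complete}}
The subgroup $\kG(S)$ is characteristic in $\kG(S)_\Q$, because $G_\Q$ has no nontrivial finitely generated normal subgroups. It is also characteristic in $\kG^\pm(S)$, because, by Lemma~\ref{korkmaz}, automorphisms preserve the multiplier of the intersection form on $H$. By Theorem~A, all automorphisms of the two groups satisfy the inertia condition. Such automorphisms are inner by \cite[Corollary~7.5]{Aut} and \cite[Theorem~1.3]{BF2}, respectively.\qed

\section{The arithmetic profinite mapping class group}
In this section, $S$ is closed and $\K$ is a number field. For Theorem~C, we have to deal with homomorphisms which are not known in advance to be bijective on centralizers. This requires two more lemmas.

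\subsection{Endomorphisms in genus $0$}
Let $X$ be an affine hyperbolic curve over a finitely generated extension $L$ of $\Q$. We use two classical facts.
\begin{itemize}
\item Let $L$ be a number field and $z\in\pi_1^{\rm et}(X_{\ol L})$. Suppose that some subgroup of $\pi_1^{\rm et}(X)$ maps onto $G_L$, normalizes $\langle z\rangle$ and acts on it through the cyclotomic character. Then $z$ lies in a cuspidal inertia group (Nakamura \cite[Theorem~2.1.1]{Nakamura}).
\item Every automorphism of $\pi_1^{\rm et}(X)$ over $G_L$ is induced by an automorphism of $X$, up to conjugation by $\pi_1^{\rm et}(X_{\ol L})$ (Tamagawa \cite{Tamagawa}).
\end{itemize}

\begin{lemma}\label{genus0}Let $e$ be an endomorphism of $\pi_1^{\rm et}((\cM_{0,N})_\K)$ over $G_\K$ which induces the identity on $H_1(\PG(S_{0,N}),\F_2)$. Then $e$ is conjugation by an element of the geometric fundamental group.
\end{lemma}

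\begin{proof}For $I\subseteq\{1,\ldots,N\}$ with $|I|\geq3$, let $p_I$ be the forgetful epimorphism onto $G_I:=\pi_1^{\rm et}((\cM_{0,I})_\K)$. We show, by induction on $|I|$, that $p_Ie$ is conjugate to $p_I$ by a geometric element. This is trivial for $|I|=3$. Let $|I|\geq4$, and put $F_a:=\ker(G_I\to G_{I\ssm a})$ for $a\in I$.

Let $\tau_{ij}$ be the twist about a curve enclosing only the points $i$ and $j$, with $i\notin I\ssm a$. By induction, $z:=p_Ie(\tau_{ij})$ lies in $F_a$. The decomposition group of the corresponding boundary divisor acts on $\langle\tau_{ij}\rangle$ through the cyclotomic character and maps onto $G_{I\ssm a}$. We apply Nakamura's criterion to the fiber of $\cM_{0,I}\to\cM_{0,I\ssm a}$ over a rational point. It shows that $z$ lies in a cuspidal inertia group of $F_a$.

We claim that $z=1$ if $i\notin I$. For $|I|=4$, the centralizer of $\tau_{ij}$ maps onto $H_1(F_a,\F_2)$, and hence so does the centralizer of $z$ in $F_a$. But a nontrivial cuspidal element has procyclic centralizer. For $|I|\geq5$, the element $z$ lies in $F_c$ for every $c\in I$. But the inertia group of $F_a$ at the cusp $b$ embeds in $G_{I\ssm c}$ for $c\neq a,b$. This proves the claim. It follows that $p_Ie=e_Ip_I$ for an endomorphism $e_I$ of $G_I$.

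Let $c_1,\ldots,c_r$ be peripheral generators of $F_a$ with product $1$. By the above and the hypothesis on homology, $e_I(c_l)$ is conjugate to an odd power of $c_l$. Let $K$ be an open subgroup of $F_a$ which contains $e_I(F_a)$, and let $K^c\lhd K$ be generated by its cuspidal inertia groups. If the cover defined by $K$ has positive genus, the classes of its cusps are independent in $K^c/[K,K^c]$. If it has genus $0$, their only relation is that the sum of all of them vanishes. So the relation $\prod e_I(c_l)=1$ forces this cover to have genus $0$ and exactly $r$ cusps. It then has degree $1$. Thus $e_I$ is surjective, and hence bijective, on $F_a$.

After a conjugation, $e_I$ is an automorphism over $G_{I\ssm a}$ which fixes the cusps of $F_a$. We conclude by applying Tamagawa's theorem to the generic fiber of $\cM_{0,I}\to\cM_{0,I\ssm a}$.
\end{proof}

\subsection{Restriction to the hyperelliptic subgroup}
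\begin{lemma}\label{alexander}Let $\rho\co\G(S)\to\kG(S)$ be a homomorphism which restricts to the inclusion on $\U_g$. Then $\rho$ is the inclusion or its conjugate by $\iota$.
\end{lemma}

\begin{proof}Let $a_1,\ldots,a_{2g+1}$ be a chain of symmetric curves. Those of odd index cut $S$ into two planar surfaces $P$ and $\iota P$. Let $d\subset P$ and $\iota d$ be the boundary curves of a neighbourhood of $a_1\cup a_2\cup a_3$. The group $\G(S)$ is generated by $\U_g$ and $\tau_d$, so we have to determine $f:=\rho(\tau_d)$.

Let $X$ be one of the two components of $S\ssm(d\cup\iota d)$. Join one of the branch points of $X/\iota$ to the others by arcs which meet only there. Their inverse images $b_1,\ldots,b_r$, with $r\geq3$, are symmetric curves which pairwise cross once, at a common point. They generate $\pi_1(X)$ and are independent in $H_1(S,\ZZ)$. The element $f$ commutes with each $\tau_{b_i}$. It is unipotent on $H$, since it is conjugate to $\tau_{a_1}$. By Theorem~\ref{stab}, it fixes the conjugacy class of each $b_i$.

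We claim that $f$ has a representative which fixes both $b_i$ and $b_j$. Choose one with $f(b_i)=b_i$, and write $f(b_j)=xb_jx^{-1}$. Consider the cover defined by an open characteristic subgroup $K$ of $\hp_1(S)$. All crossings between lifts of $b_i$ and lifts of $b_j$ have the same sign. So the closed lifts determined by $b_i$ and $xb_jx^{-1}$ have nonzero intersection number if and only if $x\in\langle b_i\rangle\langle b_j\rangle K$. Since $f$ preserves intersection numbers, this holds for all $K$. Thus $x\in\langle b_i\rangle\langle b_j\rangle$, which proves the claim.

Now choose the representative which fixes $b_1$ and $b_2$. For $i\geq3$, the claim gives
\[f(b_i)=b_1^sb_ib_1^{-s}=b_2^tb_ib_2^{-t},\qquad\mbox{for some }s,t\in\ZZ.\]
Then $b_2^{-t}b_1^s\in\langle b_i\rangle$, and so $s=t=0$ by independence in homology.

So $f$ is inner on the fundamental groups of both components of $S\ssm(d\cup\iota d)$. Since $d$ and $\iota d$ generate their own centralizers, it follows that $f=\tau_d^{\,x}\tau_{\iota d}^{\,y}$ for some $x,y\in\ZZ$. We have $x+y=1$, because $\rho(\tau_{\iota d})=\iota f\iota$ and $\tau_d\tau_{\iota d}\in\U_g$.

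Let $d'\subset P$ be a boundary curve of a neighbourhood of $a_3\cup a_4\cup a_5$. The curve $\iota d'$ is in the $\U_g$-orbit of $d$, so $\rho(\tau_{\iota d'})=\tau_{\iota d'}^{\,x}\tau_{d'}^{\,y}$. It is disjoint from $d$, so this element commutes with $f$. Restrict both elements to the four-holed sphere filled by $d$ and $d'$. We find that $\tau_d^{\,x}$ and $\tau_{d'}^{\,y}$ commute in $\kPG(S_{0,4})$, which is the free product $\langle\tau_d\rangle\amalg\langle\tau_{d'}\rangle$ (cf.\ \cite{Asada}). Hence $x=0$ or $y=0$, that is, $f=\iota\tau_d\iota$ or $f=\tau_d$.
\end{proof}

\subsection{Proof of Theorem~C}
Let $\rho\co\hG(S)_\K\to\kG(S)_\K$ be as in the statement. By Lemma~\ref{korkmaz}, $\rho(f)_\ast=\Lambda f_\ast\Lambda^{-1}$ for $f\in\hG(S)$. By Theorem~B, we can assume that $\rho(\iota)=\iota$.

Let $\hU_\K$ be the \'etale fundamental group of the stack of hyperelliptic curves over $\K$. By Theorem~B again, $\mu$ identifies it with the centralizer of $\iota$ in $\kG(S)_\K$. So $\rho$ induces an endomorphism $e$ of
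\[\hU_\K/\langle\iota\rangle=\pi_1^{\rm et}([\cM_{0,N}/\Sigma_N]_\K),\qquad\mbox{where }N=2g+2.\]

The reduction of $\Lambda$ normalizes $\Sigma_N\leq\GL(H/2H)$. After conjugating $\rho$ by an element of $\U_g$, it centralizes $\Sigma_N$. It then fixes the classes of all symmetric curves, so $\Lambda\equiv1\bmod 2$. Thus $e$ commutes with the projection to $\Sigma_N$ on the geometric subgroup. Since $\Sigma_N$ has trivial center, it does so on the whole group. Hence $e$ restricts to an endomorphism of $\pi_1^{\rm et}((\cM_{0,N})_\K)$.

The assignment $f\mapsto(f_\ast-1)/2$ induces a map
\[H_1(\PG(S_{0,N}),\F_2)\to\End(H/2H)/\F_2.\]
There is a basis $v_i$ of $H/2H$ such that the $v_i$ and the $v_i+v_j$ are classes of symmetric curves. The squares of the corresponding twists give $g(2g+1)$ independent endomorphisms. Since the source has dimension $g(2g+1)-1$, the map is injective. As $\Lambda\equiv1\bmod2$, it follows that $e$ is the identity on $H_1(\PG(S_{0,N}),\F_2)$.

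By Lemma~\ref{genus0}, after a further conjugation, $e$ is the identity on $\PG(S_{0,N})$. This subgroup has trivial centralizer in $\hG(S_{0,N})$, so $e$ is the identity on $\G(S_{0,N})$. For a symmetric curve $a$, we thus have $\rho(\tau_a)\in\{\tau_a,\iota\tau_a\}$, and the second value is excluded because $\rho(\tau_a)_\ast$ is unipotent. These twists generate $\U_g$.

By Lemma~\ref{alexander}, we can now assume that $\rho=\mu$ on $\hG(S)$. For $x\in\hG(S)_\K$, the element $\rho(x)\mu(x)^{-1}$ then lies in the center of $\kG(S)$, which is trivial. So $\rho=\mu$.

Finally, an automorphism $\phi$ of $\hG(S)_\Q$ preserves $\hG(S)$, as in the proof of Corollary~\ref{complete}. By the Neukirch-Uchida theorem, it induces an inner automorphism of $G_\Q$, which we can assume to be trivial. The last claim of the theorem follows by taking $\rho=\mu\circ\phi$.\qed

\end{document}
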